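\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Sph}{\mathbb S}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\cc}{\mathrm c}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Fisher's bound for Heisenberg ferromagnets]{Fisher's self-avoiding walk bound and the\\ Bethe critical temperature for Heisenberg ferromagnets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the classical $O(N)$ ferromagnet on an arbitrary finite graph with couplings $J_e>0$. Let $\rho_N:=I_{N/2}/I_{N/2-1}$, a ratio of modified Bessel functions. For every $N\ge1$ we prove that the two-point function $\la s_x\cdot s_y\ra$ is at most the sum of $\prod_{e\in\gamma}\rho_N(J_e)$ over the self-avoiding paths $\gamma$ from $x$ to $y$. For $N=1$ this is Fisher's inequality of 1967. The weight $\rho_N$ is optimal. It follows that correlations decay exponentially on a graph of connective constant $\mu$ whenever $\mu\rho_N(\beta)<1$, so the Bethe approximation is an upper bound on the critical temperature for all $N$. For the Heisenberg model on $\Z^3$ we get $\beta_\cc\ge0.650$. We also prove that the phase transition occurs exactly at the Bethe point on Erd\H os--R\'enyi graphs and on all locally tree-like regular graphs. The proofs adapt a ratio bound for Fourier coefficients due to Biskup and Huang, with the dimension of the spin space taking over the role of the Fourier index.
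\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
How high can the critical temperature of a ferromagnet be, given the underlying graph? For the Ising model a very good answer was found by Fisher~\cite{Fisher}, who showed that the two-point function is dominated by the generating function of self-avoiding walks with weight $\tanh\beta$ per step. Hence no ordering occurs while $\mu\tanh\beta<1$, where $\mu$ is the connective constant. Among graphs of maximal degree $\Delta$, the regular tree is therefore the first to order. Such extremality of the tree is not a general principle; Sly~\cite{Sly} constructed spin systems for which it fails.

For the $O(N)$ model, whose spins are unit vectors in $\R^N$, the counterpart of $\tanh\beta$ is the correlation $\rho_N(\beta)$ across an isolated edge. Pemantle and Steif~\cite{PS} proved that the model orders on a tree once $\rho_N(\beta)$ times the branching number exceeds one. The replica method predicts the corresponding threshold on sparse random graphs (Coolen et al.~\cite{Coolen}). For the Ising model, that prediction is confirmed by the work of Dembo and Montanari~\cite{DM}.

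On graphs with cycles, the rigorous high-temperature results for $N\ge2$ are of a different form. The mean-field bound $\beta_\cc\ge N/\Delta$ is due to Simon~\cite{Simon}. Further bounds were obtained from Ward identities by Aizenman and Simon~\cite{AS1} and from a random-walk representation by Brydges, Fr\"ohlich and Spencer~\cite{BFS}. For $N=2$, a comparison with the Ising model~\cite{AS2} gives Fisher's inequality with the weight $\tanh(\beta/2)$, which exceeds $\rho_2(\beta)$ at third order. On $\Z^d$, Kupiainen's expansion~\cite{Kupiainen} is asymptotically sharp as $N\to\infty$. Criteria for general multi-spin systems, such as the recent one of Li and Yang~\cite{LY}, involve Birkhoff's contraction coefficient, which here equals $\tanh\beta$ for every $N$. As far as we know, none of these results reaches the Bethe threshold on general graphs for any $N\ge2$. For $N\ge3$ the obstacles are familiar: the character expansion has terms of both signs, and the monotonicity tools of the Ising model are unavailable.

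\subsection{Overview}
We prove Fisher's inequality, with the weight $\rho_N$, for all $N$ and all graphs. We then use it to locate the phase transition on sparse graphs.

Our starting point is an idea of Biskup and Huang~\cite{BH}. They control the renormalization group flow of the hierarchical integer-valued Gaussian field all the way to its critical point, with no small parameter, by following the largest ratio $a(n+1)/a(n)$ of consecutive Fourier coefficients. A Peierls-type map that removes one unit of charge shows that the nonlinear flow multiplies this ratio by at most the factor predicted by linearization.

For $N=2$ the same map can be run on any graph, by removing the charge along a path. For $N\ge3$ there is no such map on configurations. What replaces it is the observation that a unit of charge can be traded for two dimensions of the spin space. We show that the two-point function is exactly a sum over self-avoiding paths along which the spins have $N+2$ components. The ratio bound then shows that returning to $N$ components costs at most $\rho_N$ per edge, whatever the rest of the graph looks like.

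\section{Main results}

\subsection{The model and the walk bound}
Let $\sigma_K$ be the uniform probability measure on the unit sphere $\Sph^{K-1}\subset\R^K$. Let $G=(V,E)$ be a finite simple graph with couplings $J_e>0$. The $O(N)$ model on $G$ is the probability measure
\begin{equation}\label{E:model}
\frac1Z\exp\Bigl\{\sum_{uv\in E}J_{uv}\,s_u\cdot s_v\Bigr\}\prod_{v\in V}\sigma_N(\dd s_v),
\end{equation}
and $\la\,\cdot\,\ra$ denotes its expectation. Writing $g$ for a fixed unit vector, put
\begin{equation}
F_K(J):=\int\e^{Jg\cdot s}\sigma_K(\dd s)\quad\text{and}\quad\rho_K(J):=\frac{F_K'(J)}{F_K(J)}=\frac{I_{K/2}(J)}{I_{K/2-1}(J)}.
\end{equation}
The function $\rho_K$ increases strictly from $0$ to $1$ on $[0,\infty)$. For instance, $\rho_1(J)=\tanh J$ and $\rho_3(J)=\coth J-1/J$. By a \emph{path} we always mean a self-avoiding one, and $|\gamma|$ is the number of edges of $\gamma$.

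\begin{theorem}[Walk bound]\label{thm-walk}
For all $N\ge1$, all finite graphs $G$, all couplings $J_e>0$ and all distinct $x,y\in V$,
\begin{equation}\label{E:walk}
0\le\la s_x\cdot s_y\ra\le\sum_{\gamma\colon x\to y}\ \prod_{e\in\gamma}\rho_N(J_e),
\end{equation}
where the sum runs over the paths in $G$ from $x$ to $y$.
\end{theorem}

On a tree the upper bound is an equality, so $\rho_N$ cannot be replaced by anything smaller. The content of the theorem lies in graphs with cycles.

Now take all couplings equal to $\beta>0$. We write $\la\,\cdot\,\ra_{G,h}$ when the term $h\sum_vg\cdot s_v$, with $h\ge0$, is added to the exponent in \eqref{E:model}. For a finite set $\Lambda$ of vertices of an infinite graph, $\la\,\cdot\,\ra_{\Lambda,h}$ refers to the subgraph induced on $\Lambda$, and $\la\,\cdot\,\ra^+_\Lambda$ to the zero-field model with all spins outside $\Lambda$ fixed to $g$. Let $c_k$ be the largest number of paths of length $k$ that start at a single vertex, and let $\mu:=\lim_kc_k^{1/k}$ be the connective constant.

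\begin{corollary}\label{cor-decay}
Consider an infinite graph of bounded degree and suppose that $\mu\rho_N(\beta)<1$. Then there are $C,c>0$ such that, for all finite $\Lambda$, all $x\in\Lambda$ and all $h\ge0$,
\begin{equation}\label{E:decay}
\sum_{y\in\Lambda}\e^{c\dist(x,y)}\la s_x\cdot s_y\ra_{\Lambda,0}\le C,\qquad
\la g\cdot s_x\ra_{\Lambda,h}\le Ch,\qquad
\la g\cdot s_x\ra^+_\Lambda\le C\e^{-c\dist(x,\Lambda^\cc)}.
\end{equation}
\end{corollary}

Thus, whether $\beta_\cc$ is defined through the decay of correlations, the susceptibility or the spontaneous magnetization,
\begin{equation}\label{E:betac}
\rho_N(\beta_\cc)\ge\frac1\mu\ge\frac1{\Delta-1}
\end{equation}
on every graph of maximal degree $\Delta$. The right-hand side is the value given by the Bethe approximation. By~\cite{PS}, it cannot be increased for the $\Delta$-regular tree.

\subsection{Sparse graphs}
The threshold is also exact on finite graphs that look like trees only locally. We consider two kinds of sequences of graphs $G_n$ on $n$ vertices:
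\begin{enumerate}
\item[(R)] $G_n$ is $\Delta$-regular for a fixed $\Delta\ge3$ and, for each $k$, has $o(n)$ cycles of length $k$. Here we set $d:=\Delta-1$.
\item[(ER)] $G_n$ is the Erd\H os--R\'enyi graph with edge probability $d/n$, for a fixed $d>0$.
\end{enumerate}
Case (R) covers graphs of growing girth and typical random regular graphs; no expansion is assumed. Let $\E$ denote expectation over the graph. Since a forest has $Z=F_N(\beta)^{|E|}$, we measure the zero-field free energy by its excess
\begin{equation}
f_n(\beta):=\frac1n\,\E\bigl[\log Z_{G_n}-|E(G_n)|\log F_N(\beta)\bigr].
\end{equation}

\begin{theorem}[Critical temperature]\label{thm-free}
Let $N\ge2$ and $\beta>0$, and assume \emph{(R)} or \emph{(ER)}.
\begin{enumerate}
\item[(1)] If $d\rho_N(\beta)\le1$, then $\lim_nf_n(\beta)=0$.
\item[(2)] If $d\rho_N(\beta)>1$, then $\liminf_nf_n(\beta)>0$.
\end{enumerate}
\end{theorem}

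For $d>1$, the limiting free energy is therefore explicit and analytic below $\beta_\star:=\rho_N^{-1}(1/d)$, and no subsequential limit of it is analytic at $\beta_\star$. In case (ER) we can also identify the order parameter. Let $m_n(h):=\frac1n\sum_v\E\la g\cdot s_v\ra_{G_n,h}$.

\begin{theorem}[Spontaneous magnetization]\label{thm-mag}
Let $N\ge2$ and $\beta>0$, and assume \emph{(ER)}.
\begin{enumerate}
\item[(1)] If $d\rho_N(\beta)<1$, then $\lim_{h\downarrow0}\sup_nm_n(h)=0$.
\item[(2)] If $d\rho_N(\beta)>1$, then $\inf_{h>0}\liminf_nm_n(h)>0$.
\end{enumerate}
\end{theorem}

\subsection{Discussion}
The bound \eqref{E:betac} is fairly accurate on the usual lattices. P\"onitz and Tittmann~\cite{PT} proved that $\mu\le4.7387$ for $\Z^3$. Since $\rho_3(0.650)<0.2109<1/4.7387$, the classical Heisenberg model on $\Z^3$ satisfies
\begin{equation}
0.650\le\beta_\cc\le0.759,
\end{equation}
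where the upper bound is the infrared bound of Fr\"ohlich, Simon and Spencer~\cite{FSS}. The mean-field bound is $0.5$, and simulations give $0.693$~\cite{CFL}. We know of no earlier rigorous lower bound that is as large.

On $\Z^d$ with $d$ large, Kesten~\cite{Kesten} showed that $\mu=2d-1-(2d)^{-1}+O(d^{-2})$. Together with $\rho_N(Nb)=b-\frac N{N+2}b^3+O(b^5)$, this turns \eqref{E:betac} into
\begin{equation}
\frac{\beta_\cc}N\ge\frac1{2d}+\frac1{(2d)^2}+\Bigl(2+\frac N{N+2}\Bigr)\frac1{(2d)^3}+O(d^{-4}).
\end{equation}
All three terms agree with the formal $1/d$ expansion of $\beta_\cc$ by Gerber and Fisher~\cite{GF}, including the dependence on $N$.

Our results leave some questions open. Corollary~\ref{cor-decay} concerns free and aligned boundary conditions, and we do not prove uniqueness of the Gibbs measure under arbitrary ones. Pemantle and Steif~\cite{PS} conjecture that aligned boundary conditions detect symmetry breaking on every graph. We also do not decide whether the magnetization vanishes when $d\rho_N(\beta)=1$, nor do we prove Theorem~\ref{thm-mag}(2) in case (R).

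\subsection{Outline}
Section~\ref{sec-ideas} states two technical theorems, a path expansion and a ratio bound, and deduces Theorem~\ref{thm-walk} from them. They are proved in Sections~\ref{sec-ratio} (ratio bound) and~\ref{sec-path} (expansion). Section~\ref{sec-sub} derives the statements about the subcritical regime, and Section~\ref{sec-super} those about the supercritical regime.

\section{Two main ideas}\label{sec-ideas}

\subsection{Removing a unit of charge}
The case $N=2$ shows how the argument of~\cite[Lemma~4.2]{BH} carries over to a general graph. It is not needed later. Expand each edge weight as $\e^{J\cos\theta}=\sum_{n\in\Z}I_n(J)\e^{\mathrm in\theta}$. Then $Z$ is the sum of $\prod_eI_{n_e}(J_e)$ over divergence-free integer flows $n$, and $Z\la s_x\cdot s_y\ra$ is the same sum over flows that carry one unit from $x$ to $y$.

A flow of the second kind is strictly positive along some path $\gamma$ from $x$ to $y$. Choose such a path and subtract one unit along it. The result is divergence-free and, together with $\gamma$, it determines the original flow. The original weight is at most the new weight times
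\begin{equation}
\prod_{e\in\gamma}\,\sup_{n\ge0}\frac{I_{n+1}(J_e)}{I_n(J_e)}.
\end{equation}
By Lemma~\ref{lem-ratio} below, the supremum is attained at $n=0$, where it equals $\rho_2(J_e)$. This proves \eqref{E:walk} for $N=2$. The choice of a path plays the part of the choice of one of the $b$ sub-blocks in~\cite{BH}.

\subsection{Charge as dimension}
For general $N$, the kernel $\e^{Js\cdot s'}$ acts on spherical harmonics of degree $n$ by a multiple of $I_{N/2-1+n}(J)$. The ratio of two consecutive coefficients is thus $\rho_{N+2n}(J)$. In this sense, one more unit of charge is the same as two more spin components. Unlike the charge, the number of components can be raised along a path without losing positivity.

Let $\gamma$ be a path with vertex set $V(\gamma)$. A \emph{monomial on $\gamma$} is a finite product $P$ of inner products $s_u\cdot s_v$ with $u,v\in V(\gamma)$, repetitions allowed. It can be evaluated on spins of any dimension $K$, so we may define
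\begin{equation}
[P]_{\gamma,K}:=\int P\,\exp\Bigl\{\sum_{uv\in\gamma}J_{uv}\,s_u\cdot s_v\Bigr\}\prod_{v\in V(\gamma)}\sigma_K(\dd s_v).
\end{equation}
Only the edges of $\gamma$ appear in the exponent. In particular, $[1]_{\gamma,K}=\prod_{e\in\gamma}F_K(J_e)$.

\begin{theorem}[Path expansion]\label{thm-path}
For each path $\gamma$ in $G$ there are weights $w_\gamma(P)\in[0,\infty]$, indexed by the monomials on $\gamma$, such that
\begin{equation}\label{E:Zexp}
Z=\sum_Pw_\gamma(P)\,[P]_{\gamma,N}
\end{equation}
for every $\gamma$ and, for all $x\ne y$,
\begin{equation}\label{E:Gexp}
Z\la s_x\cdot s_y\ra=\sum_{\gamma\colon x\to y}\Bigl(\,\prod_{e\in\gamma}\frac{J_e}N\Bigr)\sum_Pw_\gamma(P)\,[P]_{\gamma,N+2}.
\end{equation}
Here $0\cdot\infty:=0$.
\end{theorem}

The weights $w_\gamma$ encode the rest of the graph. All that matters is that they are non-negative and are the same in both formulas. The second ingredient compares the two sums term by term.

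\begin{theorem}[Ratio bound]\label{thm-ratio}
For every $K\ge1$, every path $\gamma$ and every monomial $P$ on $\gamma$,
\begin{equation}\label{E:ratio}
0\le\frac{[P]_{\gamma,K+2}}{[1]_{\gamma,K+2}}\le\frac{[P]_{\gamma,K}}{[1]_{\gamma,K}}.
\end{equation}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm-walk}]
The lower bound is immediate from \eqref{E:Gexp}. By \eqref{E:ratio} and \eqref{E:Zexp},
\begin{equation}
\sum_Pw_\gamma(P)\,[P]_{\gamma,N+2}\le Z\prod_{e\in\gamma}\frac{F_{N+2}(J_e)}{F_N(J_e)}.
\end{equation}
Insert this into \eqref{E:Gexp} and use the identity $\rho_N(J)=\frac JNF_{N+2}(J)/F_N(J)$, which is \eqref{E:rho} below.
\end{proof}

\section{Ratio bound}\label{sec-ratio}

\subsection{A single edge}
Let
\begin{equation}
b_K(n):=K(K+2)\cdots(K+2n-2),\qquad b_K(0):=1.
\end{equation}
This is the $2n$-th moment of the length of a standard Gaussian vector in $\R^K$. It obeys
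\begin{equation}\label{E:bshift}
b_K(n+1)=K\,b_{K+2}(n).
\end{equation}
Comparison with Gaussian moments gives $\int(g\cdot s)^{2n}\sigma_K(\dd s)=(2n-1)!!/b_K(n)$. Hence, for $X\in\R^K$,
\begin{equation}\label{E:Phi}
\int\e^{X\cdot s}\sigma_K(\dd s)=\Phi_K\bigl(\tfrac12|X|^2\bigr),\qquad\text{where}\quad\Phi_K(z):=\sum_{n\ge0}\frac{z^n}{n!\,b_K(n)}.
\end{equation}
By \eqref{E:bshift} we have $\Phi_K'=\Phi_{K+2}/K$. Since also $\Phi_{K+2}\le\Phi_K$ on $[0,\infty)$,
\begin{equation}\label{E:rho}
\rho_K(J)=\frac JK\,\frac{F_{K+2}(J)}{F_K(J)}\le\frac JK.
\end{equation}
Iterating, for $J>0$ and $m\ge0$ we get
\begin{equation}\label{E:Phider}
\frac{\Phi_K^{(m)}(J^2/2)}{\Phi_K(J^2/2)}=J^{-m}\prod_{i=0}^{m-1}\rho_{K+2i}(J).
\end{equation}
The next lemma is the classical Tur\'an inequality for modified Bessel functions.

\begin{lemma}\label{lem-ratio}
For all $K\ge1$ and $J>0$ we have $\rho_{K+2}(J)\le\rho_K(J)$.
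\end{lemma}

\begin{proof}
Let $T:=|g\cdot s|$. Then $\rho_K(J)$ is the mean of the increasing function $T\tanh(JT)$ under the law of $T$ induced by $\sigma_K$ and reweighted by $\cosh(JT)$. For $K=1$ we have $T=1$, and the claim is clear. For $K\ge2$ this law has density proportional to $\cosh(JT)(1-T^2)^{(K-3)/2}$ on $[0,1]$. Passing from $K$ to $K+2$ multiplies the density by the decreasing function $1-T^2$. By Chebyshev's correlation inequality, this can only lower the mean.
\end{proof}

\subsection{Integrating along the path}
We now integrate out the spins one at a time. Monomials in inner products were treated in a similar spirit, for non-interacting spins, by Herbst~\cite{Herbst}. Write $\mathfrak M_k$ for the set of partial matchings of $\{1,\dots,k\}$, and $|\pi|$ for the number of pairs in $\pi\in\mathfrak M_k$.

\begin{lemma}\label{lem-step}
Let $J>0$, $a_1,\dots,a_k\in\R^K$ and $s'\in\Sph^{K-1}$. Then
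\begin{equation}\label{E:step}
\int\prod_{j=1}^k(a_j\cdot s)\,\frac{\e^{Js'\cdot s}}{F_K(J)}\,\sigma_K(\dd s)
=\sum_{\pi\in\mathfrak M_k}A_K(\pi)\prod_{\{i,j\}\in\pi}(a_i\cdot a_j)\prod_{j\text{ unmatched}}(a_j\cdot s'),
\end{equation}
where the coefficients do not depend on the vectors and satisfy $0\le A_{K+2}(\pi)\le A_K(\pi)$.
\end{lemma}

\begin{proof}
Differentiate \eqref{E:Phi} in the directions $a_1,\dots,a_k$. Each derivative either falls on $\Phi_K$ and produces a factor $a_j\cdot X$, or falls on an earlier factor $a_i\cdot X$ and turns it into $a_i\cdot a_j$. The term indexed by $\pi$ therefore carries $k-|\pi|$ derivatives of $\Phi_K$ and $k-2|\pi|$ factors of $X$. Setting $X:=Js'$ and using \eqref{E:Phider}, we obtain \eqref{E:step} with
\begin{equation}
A_K(\pi)=J^{-|\pi|}\prod_{i=0}^{k-|\pi|-1}\rho_{K+2i}(J).
\end{equation}
The inequalities follow from Lemma~\ref{lem-ratio}.
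\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-ratio}]
We use induction on $|\gamma|$. If $\gamma$ is a single vertex, then $P=1$ on the sphere and there is nothing to prove.

Otherwise let $v$ be the last vertex of $\gamma$, let $v'$ precede it, and let $\gamma'$ be $\gamma$ with $v$ removed. Drop any factors $s_v\cdot s_v$ and write $P=P'\prod_{j=1}^k(s_{u_j}\cdot s_v)$, where $P'$ is a monomial on $\gamma'$ and $u_j\in V(\gamma')$. Integrating over $s_v$ by Lemma~\ref{lem-step}, with $J:=J_{v'v}$, gives
\begin{equation}
\frac{[P]_{\gamma,K}}{[1]_{\gamma,K}}=\sum_{\pi\in\mathfrak M_k}A_K(\pi)\,\frac{[P_\pi]_{\gamma',K}}{[1]_{\gamma',K}}.
\end{equation}
Here the $P_\pi$ are monomials on $\gamma'$ that do not depend on $K$. Both factors in each summand are non-negative, and neither increases when $K$ is replaced by $K+2$. For the first factor this is Lemma~\ref{lem-step}, and for the second it is the induction hypothesis.
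\end{proof}

\section{Path expansion}\label{sec-path}

The proof of Theorem~\ref{thm-path} combines two known devices. One is to write spherical spins as Gaussian spins with variable variances; this is a power-series form of the representation in~\cite{BFS}. The other is the expansion of a Green function over self-avoiding paths, which underlies the relation between loop-erased walks and spin systems (see Helmuth and Shapira~\cite{HS}). The point is that, when they are combined, all loops that meet the path can be resummed into a model with $N+2$ components.

\subsection{From spheres to Gaussians}
Attach a variable $t_v$ to each vertex. For $A\subseteq V$, let $L_K^A$ be the linear map on polynomials in these variables that acts by
\begin{equation}
L_K^A\Bigl(\,\prod_{v\in A}t_v^{n_v}\Bigr):=\prod_{v\in A}\frac1{b_K(n_v)}
\end{equation}
and treats the variables outside $A$ as constants. It preserves non-negativity of coefficients. By \eqref{E:bshift},
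\begin{equation}\label{E:Lshift}
L_K^A\Bigl(f\prod_{v\in A}t_v\Bigr)=K^{-|A|}L_{K+2}^A(f).
\end{equation}
We apply $L_K^A$ coefficientwise to formal power series whose coefficients are polynomials in the $t_v$. We write $t_A$ for the diagonal matrix with entries $(t_v)_{v\in A}$.

\begin{lemma}\label{lem-gauss}
Let $M$ be a symmetric matrix indexed by $A$, and put $H_M:=\frac12\sum_{u,v\in A}M_{uv}\,s_u\cdot s_v$. Then, as formal power series in the entries of $M$,
\begin{align}
\int\e^{H_M}\prod_{v\in A}\sigma_K(\dd s_v)&=L_K^A\bigl[\det(1-t_AM)^{-K/2}\bigr],\label{E:g1}\\
\int(s_x\cdot s_y)\,\e^{H_M}\prod_{v\in A}\sigma_K(\dd s_v)&=K\,L_K^A\bigl[\det(1-t_AM)^{-K/2}\bigl((1-t_AM)^{-1}t_A\bigr)_{xy}\bigr].\label{E:g2}
\end{align}
\end{lemma}

\begin{proof}
Let $E_t$ denote expectation over independent centered Gaussian vectors $s_v\in\R^K$ with covariance $t_v$ times the identity. Let $f$ be a polynomial that is homogeneous of degree $2n_v$ in each $s_v$. Polar coordinates give
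\[
E_tf=\prod_{v\in A}t_v^{n_v}b_K(n_v)\int f\prod_{v\in A}\dd\sigma_K.
\]
If some degree is odd, both integrals vanish. Thus $L_K^AE_tf=\int f\prod_v\dd\sigma_K$ for every polynomial $f$.

For small $M$, the standard Gaussian formulas identify $E_t\e^{H_M}$ with the bracket in \eqref{E:g1}, and $E_t[(s_x\cdot s_y)\e^{H_M}]$ with $K$ times the bracket in \eqref{E:g2}. Compare Taylor coefficients in $M$ and apply $L_K^A$.
\end{proof}

\subsection{Singling out the path}
For the moment, regard the $J_e$ as formal variables. Let $J$ be the symmetric matrix they form, with zeros off the edges of $G$. For $B\subseteq V$ put $D_B:=\det(1-t_BJ_{BB})$, with $D_\emptyset:=1$.

\begin{lemma}\label{lem-cramer}
For $x\ne y$,
\begin{equation}\label{E:cramer}
\bigl((1-t_VJ)^{-1}t_V\bigr)_{xy}=\sum_{\gamma\colon x\to y}\ \prod_{e\in\gamma}J_e\prod_{v\in V(\gamma)}t_v\ \frac{D_{V\smallsetminus V(\gamma)}}{D_V}.
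\end{equation}
\end{lemma}

\begin{proof}
The left-hand side is $(U^{-1})_{xy}$ for $U:=t_V^{-1}-J$. By Cramer's rule, $(U^{-1})_{xy}\det U$ is the coefficient of $U_{yx}$ in the expansion of $\det U$ over permutations. In a permutation that maps $y$ to $x$, the cycle through $y$ consists of a path $\gamma$ from $x$ to $y$ followed by the step back to $x$. This cycle has sign $(-1)^{|\gamma|}$, and the path contributes $\prod_{e\in\gamma}(-J_e)$. The remaining cycles sum to $\det U_{BB}$ with $B:=V\smallsetminus V(\gamma)$. Finally, $\det U_{BB}=D_B/\prod_{v\in B}t_v$ for every $B\subseteq V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-path}]
Fix a path $\gamma$, and put $A:=V(\gamma)$ and $B:=V\smallsetminus A$. The Schur complement formula gives
\begin{equation}\label{E:schur}
D_V=D_B\det(1-t_AM),\qquad\text{where}\quad M:=J_{AA}+\sum_{k\ge0}J_{AB}(t_BJ_{BB})^kt_BJ_{BA}.
\end{equation}
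The matrix $M$ is symmetric, does not involve $t_A$ and has no constant term in $J$. It may therefore be substituted into \eqref{E:g1}. Define
\begin{equation}
Z_{\gamma,K}:=L_N^B\Bigl[D_B^{-N/2}\int\e^{H_M}\prod_{v\in A}\sigma_K(\dd s_v)\Bigr]
=L_N^BL_K^A\bigl[D_B^{-N/2}\det(1-t_AM)^{-K/2}\bigr].
\end{equation}
By \eqref{E:g1} and \eqref{E:schur},
\begin{equation}\label{E:Zgamma}
Z=L_N^V\bigl[D_V^{-N/2}\bigr]=Z_{\gamma,N}.
\end{equation}
Next combine \eqref{E:g2} with \eqref{E:cramer}. The term of $\gamma$ contains the factor
\begin{equation}
D_V^{-N/2}\,\frac{D_B}{D_V}=D_B^{-N/2}\det(1-t_AM)^{-(N+2)/2}
\end{equation}
multiplied by $\prod_{v\in A}t_v$. Using \eqref{E:Lshift} and $|A|=|\gamma|+1$, we get
\begin{equation}\label{E:Ggamma}
Z\la s_x\cdot s_y\ra=\sum_{\gamma\colon x\to y}\Bigl(\,\prod_{e\in\gamma}\frac{J_e}N\Bigr)Z_{\gamma,N+2}.
\end{equation}

It remains to check positivity. Write $M=J^\gamma+M'$, where $J^\gamma$ retains only the entries of $J$ on the edges of $\gamma$. The entries of $M'$ are series with non-negative coefficients. So is
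\[
D_B^{-N/2}=\exp\Bigl\{\frac N2\sum_{k\ge1}\frac1k\operatorname{tr}(t_BJ_{BB})^k\Bigr\}.
\]
Treat the inner products $s_u\cdot s_v$ as indeterminates and expand
\begin{equation}
L_N^B\bigl[D_B^{-N/2}\e^{H_{M'}}\bigr]=\sum_Pw_\gamma(P)\,P.
\end{equation}
Each $w_\gamma(P)$ is a power series in $J$ with non-negative coefficients, and it does not depend on $K$. By construction, $Z_{\gamma,K}=\sum_Pw_\gamma(P)[P]_{\gamma,K}$. Hence \eqref{E:Zgamma} and \eqref{E:Ggamma} give \eqref{E:Zexp} and \eqref{E:Gexp} as identities of formal power series.

The series $[P]_{\gamma,K}$ also have non-negative coefficients, because a product of coordinates has a non-negative integral over the sphere. The left-hand sides of \eqref{E:Zexp} and \eqref{E:Gexp} are entire functions of $J$. By Tonelli's theorem, both identities remain true when positive numbers are substituted for the $J_e$.
\end{proof}

\section{Subcritical regime}\label{sec-sub}

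From now on we abbreviate $\rho:=\rho_N(\beta)$. An external field $h$ can be represented by an extra \emph{ghost} vertex, which carries the spin $g$ and is joined to every vertex with coupling $h$. By rotation invariance, letting $g$ fluctuate changes neither the partition function nor the expectation of any function of inner products. Results about \eqref{E:model} therefore apply in a field. In particular, Theorem~\ref{thm-walk} and \eqref{E:rho} give
\begin{equation}\label{E:field}
0\le\la g\cdot s_x\ra_{G,h}\le\frac hN\sum_{\gamma\text{ from }x}\rho^{|\gamma|},
\end{equation}
where the sum runs over all paths in $G$ that start at $x$, including the one of length zero.

\subsection{Decay of correlations}

\begin{proof}[Proof of Corollary~\ref{cor-decay}]
Choose $c>0$ with $\e^c\mu\rho<1$, so that $\sum_kc_k(\e^c\rho)^k<\infty$. The first two bounds in \eqref{E:decay} follow from \eqref{E:walk} and \eqref{E:field}. For the third, merge all vertices outside $\Lambda$ into one ghost vertex, adding up the couplings of parallel edges. A path from $x$ to the ghost has at least $\dist(x,\Lambda^\cc)-1$ edges inside $\Lambda$, and its last edge has weight at most one. Now apply \eqref{E:walk}.
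\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-mag}(1)]
The expected number of paths of length $k$ from a given vertex is at most $d^k$. So \eqref{E:field} gives $m_n(h)\le h/(N(1-d\rho))$.
\end{proof}

\subsection{Free energy}
To pass from the two-point function to the partition function, we need to control the whole law of $s_u\cdot s_v$.

\begin{lemma}\label{lem-two}
In the model \eqref{E:model}, let $u\ne v$ and $r:=s_u\cdot s_v$. For every $f\in C^1([-1,1])$,
\begin{equation}
(\min f')\,\la r\ra\le\la f(r)\ra-\int f(g\cdot s)\,\sigma_N(\dd s)\le(\max f')\,\la r\ra.
\end{equation}
\end{lemma}

\begin{proof}
By rotation invariance, the density of $(s_u,s_v)$ with respect to $\sigma_N\otimes\sigma_N$ has the form $q(s_u\cdot s_v)$. We claim that $q$ is non-decreasing. Take unit vectors $a,a',w$ with $a\cdot w>a'\cdot w$, and put $e:=(a-a')/|a-a'|$. Then $a$ and $a'$ have the same component orthogonal to $e$, while $a\cdot e=-a'\cdot e>0$ and $w\cdot e>0$.

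Fix $s_v=w$, and expand the Boltzmann weight in powers of the $e$-components of all spins. After integration over the spins other than $s_u$ and $s_v$, only terms that are even in their $e$-components survive. The result is a series in $s_u\cdot e$ with non-negative coefficients, and these coefficients are the same for $s_u=a$ and for $s_u=a'$. Hence $q(a\cdot w)\ge q(a'\cdot w)$.

Let $r_1,r_2$ be independent copies of $g\cdot s$ under $\sigma_N$. The difference in the statement equals
\[
\tfrac12E\bigl[(f(r_1)-f(r_2))(q(r_1)-q(r_2))\bigr],
\]
while $\la r\ra=\frac12E[(r_1-r_2)(q(r_1)-q(r_2))]$. The last integrand is non-negative, so the mean value theorem gives the claim.
\end{proof}

Let $Q(r):=\e^{\beta r}/F_N(\beta)$. Adding an edge $uv$ with coupling $\beta$ multiplies $Z/F_N(\beta)^{|E|}$ by $\la Q(s_u\cdot s_v)\ra$, computed without that edge. With $\kappa_\pm:=\beta\e^{\pm\beta}/F_N(\beta)$, Lemma~\ref{lem-two} gives
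\begin{equation}\label{E:Q}
1+\kappa_-\la s_u\cdot s_v\ra\le\la Q(s_u\cdot s_v)\ra\le1+\kappa_+\la s_u\cdot s_v\ra.
\end{equation}

\begin{proposition}\label{prop-cycles}
For every finite graph with all couplings equal to $\beta$,
\begin{equation}\label{E:cycles}
0\le\log Z-|E|\log F_N(\beta)\le\frac{\kappa_+}\rho\sum_{\mathcal C}\rho^{|\mathcal C|},
\end{equation}
where the sum runs over the cycles of the graph and $|\mathcal C|$ is the length of $\mathcal C$.
\end{proposition}

\begin{proof}
Add the edges one at a time. By \eqref{E:Q} and \eqref{E:walk}, adding $uv$ raises the middle expression by an amount between $0$ and $\kappa_+\sum_\gamma\rho^{|\gamma|}$, where $\gamma$ runs over the paths from $u$ to $v$ that use only earlier edges. These paths correspond bijectively to the cycles whose last edge is $uv$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-free}(1)]
Suppose first that $d\rho<1$. In case (ER), the expected number of cycles of length $k$ is at most $d^k$, so \eqref{E:cycles} gives $f_n(\beta)=O(1/n)$. In case (R), the number of such cycles is $o(n)$ for each $k$ and is at most $n\Delta d^{k-2}$. Then $f_n(\beta)\to0$ by \eqref{E:cycles} and dominated convergence. The case $d\rho=1$ follows because the functions $f_n$ are Lipschitz in $\beta$, uniformly in $n$.
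\end{proof}

\section{Supercritical regime}\label{sec-super}

Throughout this section $N\ge2$. We show that the linearized cavity equations hold on every graph, up to errors bounded by the correlation across a deleted edge. Above the threshold these equations have no positive solution, so the errors must be large.

\subsection{Three-spin estimates}
For a unit vector $e$, let $R_e$ be the reflection in the hyperplane orthogonal to $e$. The next proof uses the Ising model embedded by such a reflection, as in Wolff's algorithm~\cite{Wolff}.

\begin{lemma}\label{lem-three}
Let $a_1,a_2$ be smooth functions on $[-1,1]$, and let
\[
f(s,s',g):=(g\cdot s)\,a_1(s\cdot s')+(g\cdot s')\,a_2(s\cdot s').
\]
Suppose that $\int f\,\sigma_N(\dd s)$ and $\int f\,\sigma_N(\dd s')$ vanish identically. Then there is $C=C(N,f)$ such that, in every model \eqref{E:model} and for all distinct vertices $u,v,w$,
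\begin{equation}
\bigl|\la f(s_u,s_v,s_w)\ra\bigr|\le C\la s_u\cdot s_v\ra.
\end{equation}
\end{lemma}

\begin{proof}
Let $T_e$ and $T_e'$ act on functions by applying $R_e$ to $s$ and to $s'$, respectively. Let $E_e$ denote the average over $e\in\Sph^{N-1}$. We first find a smooth $\phi$ with
\begin{equation}\label{E:poisson}
f=E_e(1-T_e)(1-T_e')\phi.
\end{equation}
The operator $E_eT_e$ commutes with $O(N)$, so it acts on spherical harmonics of degree $k$ by a scalar $\theta_k$. To compute it, evaluate on $(s_1+\mathrm is_2)^k$ at $s=(1,0,\dots,0)$ and write $e_1+\mathrm ie_2=\varrho\,\e^{\mathrm i\vartheta}$. This gives, for $k\ge1$,
\begin{equation}
\theta_k=E_e\bigl(1-\varrho^2-\varrho^2\e^{2\mathrm i\vartheta}\bigr)^k=E_e(1-\varrho^2)^k=\frac{N-2}{N-2+2k}.
\end{equation}

Decompose $f=\sum_{k,l}f_{k,l}$ according to the harmonic degrees in $s$ and $s'$. Like $f$, each $f_{k,l}$ is linear in $g$ and invariant under simultaneous orthogonal transformations of $s,s',g$. Invariance under $-1$ forces $k+l$ to be odd, and the hypothesis forces $k,l\ge1$. Invariance also gives $T_eT_e'f_{k,l}(s,s',g)=f_{k,l}(s,s',R_eg)$, whose average over $e$ is $\theta_1f_{k,l}$. So the operator in \eqref{E:poisson} multiplies $f_{k,l}$ by
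\begin{equation}
\omega_{k,l}:=1-\theta_k-\theta_l+\theta_1\ge1-\theta_2=\frac4{N+2}.
\end{equation}
Since $f$ is smooth, so is $\phi:=\sum_{k,l}f_{k,l}/\omega_{k,l}$. This function is invariant and solves \eqref{E:poisson}.

Now fix $e$ and put $\phi_e:=(1-T_e)(1-T_e')\phi$. The geodesic distance from $s$ to $R_es$ is at most $\pi|s\cdot e|$. Hence $|\phi_e|\le C|s\cdot e||s'\cdot e|$, with $C$ determined by the second derivatives of $\phi$. The function $\phi_e$ is odd under reflection of $s$, odd under reflection of $s'$, and invariant under reflection of all three arguments. It follows that
\[
\phi_e=\chi_e\,(s\cdot e)(s'\cdot e),
\]
where $|\chi_e|\le C$ and $\chi_e$ is unchanged when $R_e$ is applied to any one argument.

Condition on all spins up to the reflection $R_e$. The signs of the $s_x\cdot e$ then form a zero-field Ising ferromagnet with couplings $J_{xy}|s_x\cdot e||s_y\cdot e|$. By Griffiths' first inequality, the conditional expectation of $(s_u\cdot e)(s_v\cdot e)$ is non-negative. Therefore
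\[
|\la\phi_e(s_u,s_v,s_w)\ra|\le C\la(s_u\cdot e)(s_v\cdot e)\ra=\frac CN\la s_u\cdot s_v\ra.
\]
Averaging over $e$ completes the proof.
\end{proof}

Consider a graph with couplings $\beta$ and field $h\ge0$, and two distinct vertices $o,v$. Let $\la\,\cdot\,\ra^0$ and $\la\,\cdot\,\ra^1$ denote the expectations without and with the edge $ov$. Put
\begin{equation}
Y_{ov}:=\beta\bigl[g\cdot s_v-(g\cdot s_o)(s_o\cdot s_v)\bigr].
\end{equation}

\begin{lemma}\label{lem-edge}
There is $C=C(N,\beta)$, independent of the graph and of $h$, such that
\begin{align}
\bigl|\la g\cdot s_v\ra^1-\la g\cdot s_v\ra^0-\rho\la g\cdot s_o\ra^0\bigr|&\le C\la s_o\cdot s_v\ra^0,\label{E:edge1}\\
\bigl|\la Y_{ov}\ra^1-(N-1)\rho\la g\cdot s_v\ra^0\bigr|&\le C\la s_o\cdot s_v\ra^0.\label{E:edge2}
\end{align}
\end{lemma}

\begin{proof}
Write $s:=s_o$, $s':=s_v$ and $Q:=Q(s\cdot s')$. For bounded $X$ we have $\la X\ra^1-\la XQ\ra^0=\la X\ra^1(1-\la Q\ra^0)$. By \eqref{E:Q}, this is at most $\kappa_+\|X\|_\infty\la s\cdot s'\ra^0$ in absolute value. It thus suffices to apply Lemma~\ref{lem-three}, with the ghost as the third vertex, to
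\begin{equation}
f_1:=Q\,g\cdot s'-g\cdot s'-\rho\,g\cdot s\qquad\text{and}\qquad f_2:=QY_{ov}-(N-1)\rho\,g\cdot s'.
\end{equation}
We check its hypothesis. We have $\int Q\,\sigma_N(\dd s)=1$ and $\int Q\,s\,\sigma_N(\dd s)=\rho s'$, and likewise with $s$ and $s'$ exchanged. This shows that both integrals of $f_1$ vanish, and that $\int f_2\,\sigma_N(\dd s')=0$. Finally, $QY_{ov}=\nabla(g\cdot s)\cdot\nabla Q$, where $\nabla$ is the spherical gradient in $s$. The function $g\cdot s$ is an eigenfunction of the spherical Laplacian with eigenvalue $-(N-1)$. Integration by parts therefore gives $\int QY_{ov}\,\sigma_N(\dd s)=(N-1)\rho\,g\cdot s'$.
\end{proof}

\subsection{A differential inequality}
We treat (R) and (ER) together. Let $H$ be any $\Delta$-regular simple graph on $n$ vertices, and let $G$ be obtained by retaining each edge of $H$ independently with probability $p$. Case (R) is $p=1$, and case (ER) is $H$ complete and $p=d/n$. Let $(o,v)$ be a uniformly chosen oriented edge of $H$, and include this choice in $\E$. Define
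\begin{equation}
m:=\E\la g\cdot s_o\ra_{G,h},\qquad\tau:=\E\la s_o\cdot s_v\ra^0,\qquad\lambda:=p(\Delta-1)\rho.
\end{equation}

\begin{proposition}\label{prop-ineq}
There is $C_1=C_1(N,\beta)$ such that, for all $h\ge0$ and whenever $\lambda>1$,
\begin{equation}\label{E:ineq}
m\le C_1\frac\lambda{\lambda-1}\,p\Delta\tau.
\end{equation}
\end{proposition}

\begin{proof}
Let $m_0:=\E\la g\cdot s_v\ra^0=\E\la g\cdot s_o\ra^0\ge0$. Integration by parts in $s_o$ gives the local Ward identity (compare~\cite{AS1})
\begin{equation}
(N-1)\la g\cdot s_o\ra_{G,h}=h\bigl\la1-(g\cdot s_o)^2\bigr\ra_{G,h}+\sum_{w\colon ow\in E(G)}\la Y_{ow}\ra_{G,h}.
\end{equation}
Drop the first term on the right and take expectations. Each edge of $H$ is present with probability $p$, independently of the others, so \eqref{E:edge2} yields
\begin{equation}\label{E:lower}
m\ge p\Delta(\rho m_0-C\tau).
\end{equation}
On the other hand, conditioning on the state of the edge $ov$ and using \eqref{E:edge1},
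\begin{equation}\label{E:upper}
m=(1-p)m_0+p\,\E\la g\cdot s_v\ra^1\le(1+p\rho)m_0+Cp\tau.
\end{equation}
Comparing \eqref{E:lower} with \eqref{E:upper} gives $(\lambda-1)m_0\le2Cp\Delta\tau$. Inserting this into \eqref{E:upper} proves \eqref{E:ineq} with $C_1:=4C$.
\end{proof}

\subsection{Proofs of the main results}
For the free energy we integrate \eqref{E:ineq} along a curve that trades edges for field, in the manner of Aizenman and Barsky~\cite{AB}.

\begin{proof}[Proof of Theorem~\ref{thm-free}(2)]
Let $Z_{G,h}$ be the partition function in the field $h$, and put
\begin{equation}
\psi(p,h):=\frac1n\,\E\log\frac{Z_{G,h}}{F_N(\beta)^{|E(G)|}}.
\end{equation}
Then $\psi(0,h)=\log F_N(h)$ and $\partial_h\psi=m$. By \eqref{E:Q} and the concavity of the logarithm,
\begin{equation}\label{E:dp}
\partial_p\psi=\frac\Delta2\,\E\log\la Q(s_o\cdot s_v)\ra^0\ge\frac\Delta2\log(1+\kappa_-)\,\tau\ge0.
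\end{equation}
So Proposition~\ref{prop-ineq} provides $C_2=C_2(N,\beta)>0$ such that, whenever $\lambda>1$,
\begin{equation}\label{E:diff}
\partial_h\psi\le C_2\frac\lambda{\lambda-1}\,p\,\partial_p\psi.
\end{equation}

Fix $p$ with $\lambda>1$, and set $\delta:=\frac12\log\lambda$ and $\alpha:=(1-\lambda^{-1/2})/C_2$. For $z\in[0,\delta]$, the value of $\lambda$ associated with $p\e^{-z}$ is at least $\sqrt\lambda$. By \eqref{E:diff}, the function $z\mapsto\psi(p\e^{-z},\alpha z)$ is non-increasing on this interval. Using also \eqref{E:dp}, we conclude that
\begin{equation}
\psi(p,0)\ge\psi(p\e^{-\delta},\alpha\delta)\ge\psi(0,\alpha\delta)=\log F_N(\alpha\delta)>0.
\end{equation}
The right-hand side depends only on $N$, $\beta$ and $\lambda$, and is continuous in $\lambda$. In both (R) and (ER) we have $\psi(p,0)=f_n(\beta)$ and $\lambda\to d\rho>1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-mag}(2)]
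Let $\bar s:=\frac1n\sum_vs_v$. In case (ER), $(o,v)$ is a uniform pair of distinct vertices, and the edge $ov$ is present with probability $d/n$. Hence $\tau=\E\la|\bar s|^2\ra_{G_n,h}+O(1/n)$. By Proposition~\ref{prop-ineq}, there is $C_3=C_3(N,\beta,d)$ such that, for large $n$ and all $h\ge0$,
\begin{equation}\label{E:mq}
m_n(h)\le C_3\,\E\la|\bar s|^2\ra_{G_n,h}+O(1/n).
\end{equation}

Fix $h_0>0$ and pass to a subsequence along which $m_n(h_0)$ tends to its limit inferior. The functions $h\mapsto\frac1n\E\log Z_{G_n,h}$ are convex, $1$-Lipschitz and uniformly bounded at $h=0$. Along a further subsequence they converge to a convex function $\Pi$. Adding an edge changes $\log Z_{G_n,h}$ by at most $\beta$, so the Efron--Stein inequality bounds its variance by $\beta^2dn/2$. Thus $\frac1n\log Z_{G_n,h}\to\Pi(h)$ in probability for each $h$.

Choose $h\in(0,h_0)$ at which $\Pi$ is differentiable. By rotation invariance, for each fixed $\xi\in\R^N$ we have, in probability,
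\begin{equation}
\frac1n\log\bigl\la\e^{n\xi\cdot\bar s}\bigr\ra_{G_n,h}\longrightarrow\Pi(|hg+\xi|)-\Pi(h).
\end{equation}
The limit equals $\Pi'(h)\,g\cdot\xi+o(|\xi|)$ as $\xi\to0$. The exponential Chebyshev inequality, applied with small $\xi$ in each coordinate direction, shows that $\bar s\to\Pi'(h)g$ in probability. Since $|\bar s|\le1$, it follows that $m_n(h)\to\Pi'(h)$ and $\E\la|\bar s|^2\ra_{G_n,h}\to\Pi'(h)^2$. Then \eqref{E:mq} becomes
\begin{equation}
\Pi'(h)\le C_3\,\Pi'(h)^2.
\end{equation}

All magnetizations are non-negative by \eqref{E:field}, and an isolated vertex has magnetization $\rho_N(h)$. Hence $\Pi'(h)\ge\e^{-d}\rho_N(h)>0$, and so $\Pi'(h)\ge1/C_3$. Each $m_n$ is non-decreasing by convexity. We conclude that $\liminf_nm_n(h_0)\ge1/C_3$ for every $h_0>0$.
\end{proof}

\end{document}
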